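\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[width=15cm,height=22cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\epsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Limiting empirical distribution of zeros of derivatives of every order of random polynomials.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let each zero of a polynomial $P_n$ of degree $n$ be picked by a fair coin from two deterministic arrays with the same limiting measure $\mu$. Reddy proved, under a logarithmic moment condition, that the critical points of $P_n$ converge to $\mu$ in probability. We find the limiting measure of the zeros of $P_n^{(k)}$ whenever $k/n\to t\in[0,1)$, provided the arrays are not exponentially close. The limit is given by a minimax formula, it equals $\mu$ when $t=0$, and the convergence is almost sure. Nothing is assumed about $\mu$. Consequently, for i.i.d.\ zeros with an arbitrary law, the zeros of the $\lfloor tn\rfloor$-th derivative have a deterministic limit. When only $m$ zeros are random, we show that $o(\sqrt m)$ derivatives preserve $\mu$ in probability, and that neither this range nor this mode of convergence can be improved.
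\end{abstract}

\section{Introduction}

By the Gauss--Lucas theorem, differentiation keeps the zeros of a polynomial within their convex hull. The theorem does not say how the new zeros are spread over that hull. We study this question for random polynomials of large degree, allowing the number of derivatives to be any fraction of the degree. For a polynomial $P$, we write $\M(P)$ for the uniform probability measure on its zeros, counted with multiplicity. Convergence of probability measures always means weak convergence.

\begin{definition}
A triangular array $\{a_{n,j}\}_{1\le j\le n}$ of complex numbers is \emph{$\mu$-distributed} if $\frac1n\sum_j\delta_{a_{n,j}}$ converges to the probability measure $\mu$. A sequence $\{a_j\}$ is regarded as the array $a_{n,j}=a_j$. Given two $\mu$-distributed arrays $\{a_{n,j}\}$ and $\{b_{n,j}\}$, let $\xi_{n,1},\dots,\xi_{n,n}$ be independent, with $\xi_{n,j}$ equal to $a_{n,j}$ or $b_{n,j}$ according to a fair coin, and put
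\begin{equation}\label{model}
P_n(z)=(z-\xi_{n,1})\cdots(z-\xi_{n,n}).
\end{equation}
\end{definition}

Some randomness is needed. The zeros of $z^n-1$ converge to the uniform measure $\sigma$ on the unit circle, but all its critical points are at the origin.

The model \eqref{model} is due to Reddy \cite{reddy}. He proved that $\M(P_n')\to\mu$ in probability for two sequences that differ infinitely often, and also for two arrays with
\begin{equation}\label{reddycond}
\sum_{j=1}^n\log_+\frac1{|a_{n,j}-b_{n,j}|}=o(n^2).
\end{equation}
In both cases he assumed log-Ces\`aro boundedness, which means that the averages of $\log_+|a_{n,j}|$ and $\log_+|b_{n,j}|$ over $j$ are bounded. Byun, Lee and Reddy \cite{blr} extended both results to derivatives of any fixed order.

More is known when the zeros are i.i.d.\ with law $\mu$. Following Pemantle and Rivin \cite{pr}, Kabluchko \cite{kab} proved that $\M(P_n')\to\mu$ in probability. After the works \cite{amp,mv,anp}, Zhu \cite{zhu} obtained almost sure convergence to $\mu$ for $o(n)$ derivatives. For $tn$ derivatives, O'Rourke and Steinerberger \cite{os} and Hoskins and Kabluchko \cite{hk} predicted a deterministic limit, and described it for rotationally invariant $\mu$. That case was recently proved by O'Rourke \cite{orourke}, in probability and with a logarithmic moment, and by Jalowy \cite{jalowy}, almost surely and with stronger moment conditions. Jalowy also treats some measures without symmetry, assuming uniqueness for a self-consistent equation. For real zeros the limit is known from free probability, see \cite{hk}. The removal of the moment condition and of rotational invariance are both left open in \cite{orourke}.

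We now describe the limit for an arbitrary $\mu$.

\begin{definition}
Let $\br{x}=\max(1,|x|)$. For a probability measure $\nu$ on $\C$ put
\[
u_\nu(z)=\int\log\frac{|z-x|}{\br x}\,d\nu(x).
\]
This function is subharmonic, has mean zero on the unit circle, and satisfies $\Delta u_\nu=2\pi\nu$. No moment condition is needed for this. Call a closed piecewise $C^1$ curve in $\C\setminus\{z\}$ \emph{admissible for $z$} if its winding number about $z$ is not zero. For $0\le t<1$ define
\begin{equation}\label{defV}
V_t(z)=\inf_{\gamma\text{ admissible for }z}\ \max_{\zeta\in\gamma}\ \big\{u_\mu(\zeta)-t\log|\zeta-z|\big\}.
\end{equation}
\end{definition}

The maximum principle and upper semicontinuity give $V_0=u_\mu$. Throughout, $k_n$ is a deterministic sequence of integers with $1\le k_n<n$. Our main result is the following.

\begin{theorem}\label{main}
Let $\mu$ be any probability measure on $\C$ and let $0\le t<1$. Then $V_t$ is subharmonic and
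\[
\mu_t:=\frac{1}{2\pi(1-t)}\Delta V_t
\]
is a probability measure, with $\mu_0=\mu$. Take two $\mu$-distributed arrays, and let $Z_n(\eps)$ be the union of those sets $\{a_{n,j},b_{n,j}\}$ for which $|a_{n,j}-b_{n,j}|<e^{-\eps n}$. Assume that
\begin{equation}\label{H}
|Z_n(\eps)|=o(n)\quad\text{for every }\eps>0. \tag{H}
\end{equation}
If $k_n/n\to t$, then for every neighbourhood $\mathcal N$ of $\mu_t$ there is $c>0$ such that
\[
\PP\big(\M(P_n^{(k_n)})\notin\mathcal N\big)\le e^{-cn}\quad\text{for all large }n.
\]
In particular, $\M(P_n^{(k_n)})\to\mu_t$ almost surely.
\end{theorem}

\begin{remark}
Condition \eqref{reddycond} implies \eqref{H}. Since \eqref{H} counts distinct points, the theorem also covers deterministic polynomials with $o(n)$ distinct zeros.
\end{remark}

\begin{example}
Let $\mu$ be rotationally invariant. Then
\begin{equation}\label{radial}
V_t(z)=\inf_{s>|z|}\{u_\mu(s)-t\log(s-|z|)\}.
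\end{equation}
Indeed, the circles $|\zeta|=s$ give the upper bound. The lower bound holds because every admissible curve meets the ray from $z$ pointing away from the origin. Up to a constant, \eqref{radial} is the limiting potential found in \cite{orourke}.
\end{example}

\begin{example}
Condition \eqref{H} cannot be relaxed in either of the two natural ways.

First, $o(n)$ cannot be replaced by a small multiple of $n$. Take the deterministic polynomials $z^{n-d}(z^d-1)$ with $d=\lfloor\theta n\rfloor$, so that $|Z_n(\eps)|=d+1$ and $\mu=(1-\theta)\delta_0+\theta\sigma$. For $t>1-\theta$ the $k_n$-th derivative is eventually a monomial. But $V_t(0)=0$ by \eqref{radial}, so $\mu_t$ has no atom at $0$.

Second, a single small $\eps$ is not enough. Take $a_{n,j}=e^{2\pi ij/n}$ and $b_{n,j}=(1+e^{-\eps n})a_{n,j}$, so that $Z_n(\eps)$ is empty. On $|z|=1+1/n$ we have $P_n(z)/(z^n-1)=1+O(n^2e^{-\eps n})$. Hence the coefficients of $P_n-(z^n-1)$ are $O(n^2e^{-\eps n})$. By Rouch\'e's theorem all critical points eventually lie in $|z|<e^{-\eps/2}$, although $\mu=\sigma$.
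\end{example}

As in \cite{reddy}, other models reduce to \eqref{model} by conditioning.

\begin{corollary}\label{iid}
Let $X_1,X_2,\dots$ be i.i.d.\ with an arbitrary law $\mu$ on $\C$, and let $P_n(z)=\prod_{j\le n}(z-X_j)$. If $k_n/n\to t\in[0,1)$, then $\M(P_n^{(k_n)})\to\mu_t$ almost surely.
\end{corollary}

\begin{corollary}\label{pert}
Let $\{w_j\}$ be a $\mu$-distributed sequence. Let $X_1,X_2,\dots$ be i.i.d.\ and symmetric, with $\PP(X_1=0)=0$. Let $r_j>0$ satisfy $r_j\to0$ and $\log r_j=o(j)$, and put $P_n(z)=\prod_{j\le n}(z-w_j-r_jX_j)$. If $k_n/n\to t\in[0,1)$, then $\M(P_n^{(k_n)})\to\mu_t$ almost surely.
\end{corollary}

Two sequences that merely differ infinitely often may have very few random terms, and then \eqref{H} can fail. The next theorem deals with this situation.

\begin{theorem}\label{sparse}
Take two $\mu$-distributed arrays and numbers $0<s_n\le\frac12$. Let $m_n$ be the number of $j\le n$ with
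\[
|a_{n,j}-b_{n,j}|\ge s_n\quad\text{and}\quad|a_{n,j}|,|b_{n,j}|\le 1/s_n .
\]
If $k_n=o(\sqrt{m_n})$ and $k_n\log(1/s_n)=o(n)$, then $\M(P_n^{(k_n)})\to\mu$ in probability.
\end{theorem}

For sequences that differ infinitely often, the choice $s_n=1/(n+1)$ gives $m_n\to\infty$, and the last condition follows from $k_n=o(\sqrt{m_n})$. So the theorems of \cite{reddy,blr} for such sequences hold without log-Ces\`aro boundedness, and for a growing number of derivatives.

\begin{example}\label{sharp}
There are two bounded $\sigma$-distributed sequences, with $(a_j,b_j)=(2,-2)$ for infinitely many $j$ and $a_j=b_j$ otherwise, which have the following properties. Here $s_n=\frac12$.
\begin{enumerate}
\item[(i)] For every outcome of the coins, $\M(P_n')$ fails to converge to $\sigma$.
\item[(ii)] For every $c>0$ and $k_n=\lceil c\sqrt{m_n}\rceil$, the measures $\M(P_n^{(k_n)})$ do not converge to $\sigma$ in probability.
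\end{enumerate}
Thus the mode of convergence and the range $o(\sqrt{m_n})$ in Theorem \ref{sparse} are both optimal.
\end{example}

We do not treat the regime $k_n/n\to1$. Nor do we decide in what sense, for an irregular $\mu$, the limit solves the partial differential equations proposed for this evolution.

\section{Proofs of Corollaries \ref{iid}, \ref{pert} and of Example \ref{sharp}.}

\begin{proof}[Proof of Corollary \ref{iid}]
Let $\{a_j\}$ and $\{b_j\}$ be independent i.i.d.\ samples from $\mu$. Choosing between them by fair coins produces an i.i.d.\ sample from $\mu$. By Fubini's theorem it is enough to check that the pair of sequences almost surely satisfies the hypotheses of Theorem \ref{main}.

Both sequences are almost surely $\mu$-distributed. For a finite set $F$, a number $s>0$ and large $n$,
\[
|Z_n(\eps)|\le|F|+2\,\#\{j\le n:\ |a_j-b_j|<s,\ \{a_j,b_j\}\not\subset F\}.
\]
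The law of large numbers gives $\limsup|Z_n(\eps)|/n\le2\,\PP(|a_1-b_1|<s,\ \{a_1,b_1\}\not\subset F)$. Along a sequence, let $s$ decrease to $0$ and let $F$ increase to the set of atoms of $\mu$. The bound tends to $0$, because $a_1=b_1$ almost surely occurs only at an atom.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pert}]
Put $a_j=w_j+r_jX_j$ and $b_j=w_j-r_jX_j$. By symmetry, choosing between them by fair coins gives the required law. By the law of large numbers, almost surely $\#\{j\le n:|r_jX_j|>s\}=o(n)$ for every $s>0$. So both sequences are $\mu$-distributed. Also $\min_{j\le n}r_j\ge e^{-o(n)}$. Hence for large $n$ the inequality $|a_j-b_j|<e^{-\eps n}$ forces $|X_j|<e^{-\eps n/2}$, and almost surely this holds for only $o(n)$ indices $j\le n$. Theorem \ref{main} now applies.
\end{proof}

\begin{proof}[Proof of Example \ref{sharp}]
Let $F$ be a polynomial with $F(0)=1$ and no zeros in $|z|\le r$, where $r>1$. Let $R_N$ be the sum of $(z/r)^N$ and the Taylor polynomial of $1/F$ of degree $N-1$. Then
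\[
FR_N=1+O(z^N)\quad\text{as }z\to0.
\]
As $N\to\infty$, we have $R_N\to1/F$ on $|z|<r$ and $R_N/(z/r)^N\to1$ on $|z|>r$, uniformly away from the circle $|z|=r$. So all zeros of $R_N$ approach this circle. The polynomial $R_N(rz)$ has first and last coefficients $1$, and the sum of the moduli of its coefficients is bounded. By the Erd\H os--Tur\'an theorem \cite{et}, the arguments of its zeros become equidistributed.

We build the sequences in stages $m=1,2,\dots$. Stage $m$ begins by appending the pair $(2,-2)$. Then, for each pair of integers $x,y\ge0$ with $x+y\le m$ in turn, we append a block of common terms. This block consists of the zeros of $R_N$ for
\[
F(z)=D(z)(1-z/2)^x(1+z/2)^y,
\]
where $D(0)=1$ and the zeros of $D$ are all the earlier common terms. If $n_0$ terms precede the block, put $q=\lceil\sqrt{n_0}\rceil$. Choose $r$ near $1$ and then $N\ge n_0$ large, so that the new zeros lie in $1<|z|<1+1/n_0$ and each of $q$ equal sectors contains at least $(1-1/q)N/q$ of them. List them in rounds of one zero from each sector, with the leftover zeros at the end. All but $o(n)$ of the first $n$ terms then belong to complete rounds, and the empirical measures of the rounds tend to $\sigma$. So both sequences are $\sigma$-distributed.

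Let $n$ be the end of the block $(x,y)$ in stage $m$, so that $m_n=m$. Let $X$ be the number of random zeros equal to $2$. If $x\le X\le m-y$, then $P_n=G\cdot(1+O(z^N))$ with $\deg G=m-x-y$. For $k>m-x-y$, the derivative $P_n^{(k)}$ therefore vanishes at $0$ to order at least $N-k\ge n/2-k$. For (i), take $x=X$, $y=m-X$ and $k=1$. For (ii), take $x=y=\lfloor(m-k_n)/2\rfloor+1$. By the central limit theorem, $\PP(x\le X\le m-y)$ then stays bounded away from $0$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{sparse}.}

\subsection{Outline of proofs.}

Put $\ell_x(z)=(z-x)/\br x$, and call a product of such factors a \emph{normalized} polynomial. From now on $P_n$ is normalized, which does not affect any zeros. If $P$ is normalized of degree $N$, then
\[
\tfrac1N\log|P|=u_{\M(P)},\qquad \max_{|z|=1}|P|\ge1,
\]
and the moduli of the coefficients of $P$ have sum at most $2^N$. For $P=\sum c_lz^l$ and $k\ge1$ write
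\[
T_kP=\sum_{l<k}c_lz^l,\qquad S_kP=\sum_{l\ge k}c_lz^l,\qquad H_kP(x)=x^{1-k}\,T_kP(x).
\]
We say that $P$ is \emph{$(k,\beta)$-flat} if $|c_l|\le\beta$ for all $l\ge k$.

Cauchy's formula bounds $\frac1n\log|P_n^{(k_n)}/k_n!|$ asymptotically from above by $V_t$. If this bound is not attained, then $P_n$ is flat after an affine change of variable. So the two theorems reduce to the following statements.

\begin{proposition}\label{propA}
Under the hypotheses of Theorem \ref{main}, suppose that $V:=V_t(0)>-\infty$, and let $\eps>0$. There is $c>0$ such that, for large $n$, the probability that $P_n$ is $(k_n,e^{n(V-\eps)})$-flat is at most $e^{-cn}$.
\end{proposition}

\begin{proposition}\label{propB}
Under the hypotheses of Theorem \ref{sparse}, for every $\eps>0$ the probability that $P_n$ is $(k_n,e^{-\eps n})$-flat tends to $0$.
\end{proposition}

The main step is Lemma \ref{key}. It integrates $(T_kP/P)'$ along a path that crosses the mountain pass in \eqref{defV}, and concludes that $H_kP$ is large at some zero of a flat polynomial $P$. We then show that this happens at a positive proportion of the zeros, and that changing such a zero destroys flatness.

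Several ingredients have precedents. For $k_n=o(n)$ and i.i.d.\ zeros, Zhu \cite{zhu} also passes from a gap between potentials to small Taylor coefficients, and evaluates a truncated series at the zeros. Two bad outcomes that differ in few coordinates are compared in \cite{blr}. For finitely supported $\mu$, the function in braces in \eqref{defV} is studied by the saddle point method in \cite{bhs}, and H\"agg and Shapiro \cite{hs} select the saddle by a connectivity condition at a barrier level. The chain argument for Proposition \ref{propB} follows Erd\H os \cite{erdos} and Lubell \cite{lubell}.

We use the following standard result \cite[Theorem 4.1.9]{hor}.

\paragraph{Compactness and Hartogs' lemma.} A sequence of subharmonic functions on $\C$ that is locally uniformly bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function. If subharmonic functions $w_n$ converge as distributions to a subharmonic function $w$, then
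\begin{equation}\label{hartogs}
\limsup_n\,\max_K(w_n-f)\le\max_K(w-f)
\end{equation}
for every compact set $K$ and every continuous function $f$ on $K$.

\medskip
If $\nu_n\to\mu$, then $u_{\nu_n}\to u_\mu$ as distributions. This is because the integral of $\log(|z-x|/\br x)$ against a test function of $z$ is bounded and continuous in $x$. We write $u=u_\mu$.

We also need lower bounds on circles. For $\tau>0$ and $a\ge0$,
\begin{equation}\label{avg}
\frac1\tau\int_\tau^{2\tau}\log|r-a|\,dr\ge\log\max(\tau,a)-4 .
\end{equation}
To see this, scale to $\tau=1$. The left side is always at least $-1-\log2$, which settles $a\le4$. For $a>4$ use $|r-a|\ge a/2$. Now define the bounded continuous function
\[
g_{\zeta_0,\tau}(x)=\frac1\tau\int_\tau^{2\tau}\log\frac{\big|r-|x-\zeta_0|\big|}{\br x}\,dr\ \ge\ \log\frac{\max(\tau,|x-\zeta_0|)}{\br x}-4 .
\]
For every probability measure $\nu$, the triangle inequality gives
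\begin{equation}\label{circle}
\frac1\tau\int_\tau^{2\tau}\min_{|\zeta-\zeta_0|=r}u_\nu(\zeta)\,dr\ge\int g_{\zeta_0,\tau}\,d\nu .
\end{equation}
If $u(\zeta_0)>-\infty$, then Fatou's lemma gives
\begin{equation}\label{fatou}
\liminf_{\tau\to0}\int g_{\zeta_0,\tau}\,d\mu\ge u(\zeta_0).
\end{equation}

\subsection{Reduction to Propositions \ref{propA} and \ref{propB}.}

\begin{lemma}\label{growth}
If $0<t<1$, then $\liminf_{|z|\to\infty}V_t(z)/\log|z|\ge1-t$.
\end{lemma}

\begin{proof}
Fix $0<\eta<\min(t,1-t)$, and $R\ge1$ with $\mu(|x|>R)\le\eta$. Let $|z|\ge2R$ and let $\gamma$ be admissible for $z$. Let $\zeta_0$ be a point of $\gamma$ of largest modulus $M$, and put $s=\max_\gamma|\zeta-z|$. Since $z$ lies in the convex hull of $\gamma$, we have $M\ge|z|$ and $s\le\operatorname{diam}\gamma\le2M$. So $\gamma$ meets every circle about $\zeta_0$ of radius at most $s/2$.

Apply \eqref{circle} with $\tau=s/4$. The ratio $\max(\tau,|x-\zeta_0|)/\br x$ is at least $M/(2R)\ge1$ when $|x|\le R$, and it is at least $s/(8M)$ for all $x$. Therefore
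\begin{align*}
\max_\gamma\{u(\zeta)-t\log|\zeta-z|\}&\ge(1-\eta)\log\frac M{2R}+\eta\log\frac s{8M}-4-t\log s\\
&=(1-\eta-t)\log M+(t-\eta)\log\frac Ms-C,
\end{align*}
where $C$ does not depend on $z$ or $\gamma$. Since $M\ge|z|$ and $M/s\ge\frac12$, the lemma follows by letting $\eta\to0$.
\end{proof}

Fix $t$ and $k_n$ with $k_n/n\to t$. The function $V_t$ is upper semicontinuous, since an admissible curve stays admissible for nearby points. It is not identically $-\infty$, by Lemma \ref{growth} or because $V_0=u$. Choose countably many points $z_i$ such that the pairs $(z_i,V_t(z_i))$ are dense in the graph of $V_t$ over $\{V_t>-\infty\}$. A \emph{test} is a triple $(z_i,\rho,\eps)$ with $\rho,\eps$ positive and rational. A normalized polynomial $P$ of degree $n$ \emph{fails} this test if
\[
\max_{|z-z_i|\le\rho}\big|P^{(k_n)}(z)/k_n!\big|\le e^{n(V_t(z_i)-\eps)} .
\]

\begin{lemma}\label{tests}
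Let $Q_n$ be normalized polynomials of degree $n$, for $n$ in an infinite set. Suppose that $\M(Q_n)\to\mu$ and that each test is failed by only finitely many $Q_n$. Then $V_t$ is subharmonic, $\mu_t$ is a probability measure, and $\M(Q_n^{(k_n)})\to\mu_t$.
\end{lemma}

\begin{proof}
Put $v_n=\frac1n\log|Q_n^{(k_n)}/k_n!|$. Cauchy's estimate on the unit circle about $z$ gives $v_n(z)\le\log(2+|z|)$. Cauchy's formula on an admissible curve, together with \eqref{hartogs}, gives $\limsup v_n(z)\le V_t(z)$ for every $z$.

Because of the tests, no subsequence of $v_n$ tends to $-\infty$ locally uniformly. Let $v$ be any subharmonic subsequential limit in $L^1_{\rm loc}$. Then $v\le V_t$ almost everywhere. Averaging over small discs and using upper semicontinuity of $V_t$, we get $v\le V_t$ everywhere. Conversely, \eqref{hartogs} gives $\max_{|z-z_i|\le\rho}v\ge V_t(z_i)-\eps$ for every test. Upper semicontinuity of $v$ yields first $v(z_i)\ge V_t(z_i)$, and then, by the choice of the $z_i$, that $v\ge V_t$ everywhere.

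Thus $V_t$ is subharmonic and $v_n\to V_t$ in $L^1_{\rm loc}$. Taking Laplacians, $\M(Q_n^{(k_n)})\to\mu_t$ vaguely, so $\mu_t$ has mass at most $1$. For $t>0$, Jensen's formula and Lemma \ref{growth} show that the mass is at least $1$. For $t=0$ we have $\mu_t=\mu$. Hence the convergence is weak.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{main} and \ref{sparse}, given the propositions]
In Theorem \ref{sparse} we have $t=0$. By Hoeffding's inequality, $\PP(\M(P_n)\notin\U)$ is exponentially small for each neighbourhood $\U$ of $\mu$.

Fix a test $(z_i,\rho,\eps)$ and apply the map $x\mapsto(x-z_i)/\rho$ to the arrays and to $\mu$. The hypotheses of either theorem are preserved, with $s_n$ replaced by a constant multiple. Mark the transformed objects with a tilde. The function $h(x)=\log\big(\rho\br{(x-z_i)/\rho}/\br x\big)$ is bounded and continuous. With $\kappa_n=\int h\,d\M(P_n)$ and $\kappa=\int h\,d\mu$, we have
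\[
P_n(z_i+\rho\zeta)=e^{n\kappa_n}\tilde P_n(\zeta),\qquad \tilde V_t(0)=V_t(z_i)+t\log\rho-\kappa .
\]
Suppose that $n$ is large, $|\kappa_n-\kappa|<\eps/4$, and $P_n$ fails the test. Then
\[
\frac{\tilde P_n^{(k_n)}(\zeta)}{k_n!}=\sum_{l\ge k_n}\binom l{k_n}\tilde c_l\,\zeta^{l-k_n}
\]
is bounded by $\beta=e^{n(\tilde V_t(0)-\eps/2)}$ on the unit disc. By Cauchy's estimates, $\tilde P_n$ is $(k_n,\beta)$-flat. Note that $\tilde V_0(0)=u_{\tilde\mu}(0)\le0$. By the propositions, each test is therefore failed with exponentially small probability in Theorem \ref{main}, and with probability $o(1)$ in Theorem \ref{sparse}.

Arrays satisfying \eqref{H} exist for every $\mu$: take any $\mu$-distributed array and put $b_{n,j}=a_{n,j}+1/n$. The Borel--Cantelli lemma then provides a sequence to which Lemma \ref{tests} applies. This proves the assertions about $V_t$ and $\mu_t$.

Finally, enumerate the tests, and let $\U_1\supset\U_2\supset\cdots$ be a neighbourhood base at $\mu$. Given a neighbourhood $\mathcal N$ of $\mu_t$, there is $p$ with the following property. If $P$ is normalized of degree $n\ge p$, has $\M(P)\in\U_p$, and fails none of the first $p$ tests, then $\M(P^{(k_n)})\in\mathcal N$. Indeed, counterexamples for every $p$ would contradict Lemma \ref{tests}. A union bound over these $p+1$ conditions proves both theorems.
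\end{proof}

\subsection{Proof of Proposition \ref{propA}.}

The first lemma is deterministic.

\begin{lemma}\label{key}
Suppose that $V=V_t(0)>-\infty$, and let $\eps>0$. There are a neighbourhood $\U$ of $\mu$ and numbers $\delta>0$ and $N_0$ with the following property. Let $Q$ be normalized of degree $N\ge N_0$ with $\M(Q)\in\U$. Let $k\ge1$ satisfy $|k/N-t|<\delta$, and put $\beta=e^{N(V-\eps)}$. If $Q$ is $(k,\beta)$-flat, then $Q$ has a zero $x$ with $|x|>1$ and $|H_kQ(x)|>\beta$.
\end{lemma}

\begin{proof}
\emph{Step 1: a continuum across the pass.} For $R\ge1$ we have $g_{0,R}(x)\ge\log_+(R/\br x)-4$. Since $t<1$, we can fix $R\ge1$ with
\begin{equation}\label{big}
\int g_{0,R}\,d\mu>t\log(2R)+2 .
\end{equation}
Consider the compact set
\[
K=\{\zeta:\ \tfrac12\le|\zeta|\le3R,\ \ u(\zeta)-t\log|\zeta|\ge V\}.
\]
Some component $K_0$ of $K$ meets both boundary circles of the annulus. Otherwise $K$ would split into disjoint compact sets $K'$ and $K''$, missing the outer and the inner circle respectively. There would then be a polygonal cycle that has index one about $K'\cup\{|\zeta|\le\frac12\}$ and avoids both this set and $K''\cup\{|\zeta|\ge3R\}$. One of its closed curves is admissible for $0$. On that curve the maximum of $u(\zeta)-t\log|\zeta|$ is less than $V$, contrary to \eqref{defV}.

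By \eqref{fatou} and compactness, we can cover $K_0$ by finitely many open discs, with centres $\zeta_i\in K_0$ and radii $\tau_i\le\frac1{10}$, such that
\begin{equation}\label{small}
\int g_{\zeta_i,\tau_i}\,d\mu>u(\zeta_i)-\frac\eps8,\qquad\text{and}\qquad\big|\log|\zeta/\zeta_i|\big|<\frac\eps8\ \text{ for }|\zeta-\zeta_i|\le2\tau_i .
\end{equation}
Let $\U$ be the set of $\nu$ for which the inequalities \eqref{big} and \eqref{small} remain true when the integrals are taken against $\nu$. Below, $\delta$ is small and $N_0$ is large in terms of these fixed data.

\emph{Step 2: a path on which $Q$ is large.} Let $x_1,\dots,x_N$ be the zeros of $Q$, and put $\Sigma(\zeta)=1+\sum_j|\zeta-x_j|^{-1}$. On the circle $|\zeta-\zeta_i|=r$ we have
\[
\Sigma(\zeta)^{1/2}\le1+\sum_j\big|r-|x_j-\zeta_i|\big|^{-1/2}.
\]
The mean of the right side over $r\in[\tau_i,2\tau_i]$ is at most $1+3N\tau_i^{-1/2}$. By Jensen's inequality, the mean of its logarithm is $O(\log N)$. Combining this with \eqref{circle}, we find $r_i\in[\tau_i,2\tau_i]$ such that on the circle $C_i=\{|\zeta-\zeta_i|=r_i\}$
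\[
\frac1N\log\frac{|Q|}{\Sigma}\ge u(\zeta_i)-\frac\eps4\ge V+t\log|\zeta_i|-\frac\eps4 .
\]
On $C_i$ we also have $\frac{k-1}N\log|\zeta|\le t\log|\zeta_i|+\eps/4$. Hence $Q$ has no zeros on $C_i$, and
\begin{equation}\label{onC}
\frac{\beta\,|\zeta|^{k-1}\Sigma(\zeta)}{|Q(\zeta)|}\le e^{-N\eps/2}\qquad(\zeta\in C_i).
\end{equation}
In the same way, \eqref{big} and \eqref{circle} give $r_\infty\in[R,2R]$ with
\begin{equation}\label{onbig}
|Q(\zeta)|\ge(2R)^{tN}e^{2N}\qquad(|\zeta|=r_\infty).
\end{equation}

Keep only those $C_i$ whose open discs are maximal under inclusion. These discs still cover the connected set $K_0$. If two of them intersect, then so do their boundaries. So the union of the retained circles is connected. It contains a point $\zeta'$ with $|\zeta'|<1$, and a point of modulus greater than $3R$. It therefore contains a path from $\zeta'$ to a point $\zeta''$ with $|\zeta''|=r_\infty$. The length of this path is bounded independently of $Q$ and $N$.

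\emph{Step 3: integration along the path.} Write $Q=\sum c_l\zeta^l$, $T=T_kQ$ and $S=S_kQ$. Consider the rational function
\[
E=\zeta^{1-k}\Big(T'-T\frac{Q'}Q\Big)=\zeta^{1-k}\Big(S\frac{Q'}Q-S'\Big).
\]
The first expression shows that $E$ vanishes at infinity. The second shows that $E$ is holomorphic at $0$, and that its other singularities are at most simple poles at the $x_j$. Computing the residues, we obtain
\begin{equation}\label{identity}
\Big(\frac TQ\Big)'=\frac{\zeta^{k-1}E}{Q}=\frac{\zeta^{k-1}}{Q}\sum_{j=1}^N\frac{\alpha_j}{\zeta-x_j},\qquad\alpha_j=\sum_{l\ge k}c_lx_j^{\,l-k+1}.
\end{equation}
If $|x_j|\le1$, then $|\alpha_j|\le N\beta$ by flatness. If $|x_j|>1$, then $\alpha_j=-H_kQ(x_j)$ because $Q(x_j)=0$.

Suppose the conclusion of the lemma is false. Then $|\alpha_j|\le N\beta$ for all $j$. By \eqref{onC} and \eqref{identity}, $|(T/Q)'|\le Ne^{-N\eps/2}$ along the path. At its starting point, $|S(\zeta')|\le N\beta|\zeta'|^{k-1}$, so \eqref{onC} gives $|1-T/Q|\le Ne^{-N\eps/2}$ there. Hence $|T(\zeta'')/Q(\zeta'')|\ge\frac12$. But $|T(\zeta'')|\le2^N(2R)^k$, so \eqref{onbig} gives
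\[
|T(\zeta'')/Q(\zeta'')|\le2^N(2R)^{\delta N}e^{-2N}\le e^{-N}.
\]
This is a contradiction.
\end{proof}

Put $\chi(x,y)=|x-y|/(\br x\br y)$, and note that $\chi\le2$.

\begin{lemma}\label{mult}
Let $P$ be $(k,\beta)$-flat and let $A=\ell_{y_1}\cdots\ell_{y_d}$. Then $AP$ is $(k+d,2^d\beta)$-flat. Moreover, for $|x|\ge1$,
\[
\Big|\,|H_{k+d}(AP)(x)|-|H_kP(x)|\prod_{i=1}^d\chi(x,y_i)\Big|\le d\,2^d\beta .
\]
\end{lemma}

\begin{proof}
The polynomial $A\,T_kP$ has degree less than $k+d$. The coefficients of $A\,S_kP$ are at most $2^d\beta$ in modulus, and they vanish in degrees below $k$. This proves flatness. It also shows that $T_{k+d}(AP)-A\,T_kP$ consists of at most $d$ terms, each of degree less than $k+d$ and with coefficient at most $2^d\beta$ in modulus. Divide by $x^{k+d-1}$ and use $|A(x)/x^d|=\prod_i\chi(x,y_i)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propA}]
We drop the index $n$ from the arrays and from $k_n$, and take $n$ large. It is enough to bound the probability of $(k,\beta)$-flatness, where $0<\eps\le1$ and
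\[
\beta=e^{n(V-5\eps)}.
\]
We also put $\beta'=e^{n(V-2\eps)}$. For an outcome $\omega$ of the $n$ coins, let $\xi_j$ be the chosen member of the $j$-th pair and $\xi_j'$ the other member.

Take $\U$ and $\delta$ from Lemma \ref{key}. Choose $\eta>0$ with $3\eta(|V|+2)\le\eps/2$, and a neighbourhood $\U'$ of $\mu$, both so small that the following holds. Whenever $\M(P_n)\in\U'$ and $A$ has degree $D\le3\eta n$, we have
\[
\M(AP_n)\in\U\qquad\text{and}\qquad\Big|\frac{k+D}{n+D}-t\Big|<\delta .
\]
Let $\mathcal B$ be the set of outcomes for which $P_n$ is $(k,\beta)$-flat and $\M(P_n)\in\U'$. By Hoeffding's inequality it suffices to bound $\PP(\mathcal B)$.

Fix an integer $L\ge1$ with $2e^{-L}\le e^{V-2\eps}$. Put $p=\eta/(2L)$ and $M=8/(p\eta)$. For a given outcome define
\[
\lambda_{ji}=\min\Big\{n,\ \log_+\frac1{\chi(\xi_j,\xi_i')}\Big\}.
\]
Then $\chi(\xi_j,\xi_i')\le2e^{-\lambda_{ji}}$ always, and $\chi(\xi_j,\xi_i')\ge e^{-\lambda_{ji}}$ when $\lambda_{ji}<n$. Call $j$ \emph{crowded} if $\sum_{i\ne j}\lambda_{ji}>Mn$.

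Let $Z$ be the union of the sets $\{a_j,b_j\}$ with $\chi(a_j,b_j)<e^{-\eps n}$. By tightness, only $o(n)$ pairs have a member of modulus greater than $n$. The other pairs that contribute to $Z$ satisfy $|a_j-b_j|<e^{-\eps n/2}$. So $|Z|=o(n)$ by \eqref{H}. Call $j$ \emph{pinned} if it is not crowded and
\[
|\xi_j|>1,\qquad\xi_j\notin Z,\qquad|H_kP_n(\xi_j)|>\beta' .
\]

\emph{Step 1: every $\omega\in\mathcal B$ has at least $\eta n$ pinned indices.} Suppose that some $\omega\in\mathcal B$ has fewer. We construct a multiplier $A$ for which $AP_n$ contradicts Lemma \ref{key}.

Let $G$ contain each index independently with probability $p$, and put $Y_j=\frac1n\sum_{i\in G\setminus\{j\}}\lambda_{ji}$. This is a sum of independent variables with values in $[0,1]$, so its variance is at most its mean. For crowded $j$ the mean exceeds $pM=8/\eta$, and Chebyshev's inequality gives $\PP(Y_j<1)\le\eta/2$. Since $L|G|$ has mean $\eta n/2$, we can fix $G$ so that
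\[
L|G|+\#\{j\text{ crowded}:Y_j<1\}\le\eta n .
\]
Let $A$ be the normalized polynomial with the following zeros:
\begin{itemize}
\item the points $\xi_i'$ with $i\in G$, each taken $L$ times;
\item the points $\xi_j$ for which $j$ is pinned, or $j$ is crowded and $Y_j<1$;
\item the points of $Z$.
\end{itemize}
Its degree $D$ is at most $3\eta n$. We claim that every zero $x$ of $AP_n$ with $|x|>1$ satisfies
\[
|H_kP_n(x)|\prod_{A(y)=0}\chi(x,y)\le2^D\beta',
\]
where the product is taken with multiplicity. The left side vanishes if $A(x)=0$. Otherwise $x=\xi_j\notin Z$ for an index $j$ that is not pinned. If $j$ is not crowded, then $|H_kP_n(x)|\le\beta'$ and the claim follows. If $j$ is crowded, then $Y_j\ge1$, so the left side is at most $2^n\cdot2^De^{-Ln}\le2^D\beta'$.

By Lemma \ref{mult}, the coefficients of $AP_n$ in degrees at least $k+D$, and the values of $H_{k+D}(AP_n)$ at all these zeros, have modulus at most
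\[
(1+D)2^D\beta'\le e^{(n+D)(V-\eps)}.
\]
The last inequality follows from the choice of $\eta$. This contradicts Lemma \ref{key}.

\emph{Step 2: pinned zeros cannot be changed.} Put $\theta=\eps/(2M)$ and $d=\lfloor\theta n\rfloor$. Let $I$ be a set of $d$ indices. Call $j\in I$ \emph{isolated} for $(\omega,I)$ if $j$ is pinned and $\sum_{i\in I\setminus\{j\}}\lambda_{ji}<\eps n$. We claim that if $\omega,\tilde\omega\in\mathcal B$ agree outside $I$, then they agree at every index that is isolated for $(\omega,I)$.

Let $J\subset I$ be the set where they differ, and suppose that $j\in J$ is isolated. Let $P$ and $\tilde P$ be the two polynomials. With $\xi_i,\xi_i'$ referring to $\omega$, put $A=\prod_{i\in J}\ell_{\xi_i}$ and $B=\prod_{i\in J}\ell_{\xi_i'}$. Then $BP=A\tilde P$. Apply Lemma \ref{mult} to both sides at $x=\xi_j$, which is a zero of $A$. We get
\[
|H_kP(\xi_j)|\prod_{i\in J}\chi(\xi_j,\xi_i')\le2d\,2^d\beta .
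\]
The factor with $i=j$ is at least $e^{-\eps n}$ because $\xi_j\notin Z$. The other factors have product at least $e^{-\eps n}$ because $j$ is isolated. So the left side is at least $\beta'e^{-2\eps n}=e^{\eps n}\beta$. This is impossible for large $n$, since $d\le\eps n/2$.

\emph{Step 3: counting.} Choose $I$ uniformly among the sets of $d$ indices, independently of $\omega$. Call $(\omega,I)$ \emph{good} if $\omega\in\mathcal B$ and at least $\eta d/4$ indices are isolated.

Fix $\omega\in\mathcal B$ and a pinned index $j$. Given $j\in I$, the sum $\sum_{i\in I\setminus\{j\}}\lambda_{ji}$ has mean at most $\theta Mn=\eps n/2$. By Markov's inequality, $j$ is then isolated with probability at least $\frac12$. By Step 1, the number of isolated indices has mean at least $\eta d/2$. This number never exceeds $d$, so
\[
\PP\big((\omega,I)\text{ is good}\big)\ge\frac\eta4\,\PP(\mathcal B).
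\]
Now condition on $I$ and on the coins outside $I$. If some completion $\omega^*$ makes $(\omega^*,I)$ good, then by Step 2 every completion in $\mathcal B$ agrees with $\omega^*$ at a fixed set of at least $\eta d/4$ indices of $I$. So in every case the conditional probability of being good is at most $2^{-\eta d/4}$. Therefore $\PP(\mathcal B)\le(4/\eta)2^{-\eta d/4}$, which is exponentially small in $n$.
\end{proof}

\subsection{Proof of Proposition \ref{propB}.}

We drop the index $n$ from the arrays and from $k_n,m_n,s_n$. In this subsection, flat means $(k,\beta)$-flat with $\beta=e^{-\eps n}$.

Tile the plane by squares of side $s/4$, and colour them red or blue by independent fair coins. For each of the $m$ indices $j$ counted in Theorem \ref{sparse}, the square of $a_j$ lies outside the $3\times3$ block centred at the square of $b_j$. With probability $2^{-10}$ the square of $a_j$ is red and this whole block is blue. Hence there is a set $J_0$ of $m'\ge2^{-10}m$ of these indices such that
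\begin{equation}\label{sep}
|a_i-b_j|\ge s/4\qquad\text{for all }i,j\in J_0 .
\end{equation}

\begin{lemma}\label{rouche}
Fix an integer $L\ge1$ and let $n$ be large. Suppose that $\tilde P$ is obtained from an outcome $P$ by replacing $a_j$ with $b_j$ for $j\in J$, where $J\subset J_0$ and $k\le|J|\le Lk$. Then $P$ and $\tilde P$ are not both flat.
\end{lemma}

\begin{proof}
Suppose they are. Put $d=|J|$, so that $d\log(1/s)=o(n)$. Let $A=\prod_{j\in J}\ell_{a_j}$, $B=\prod_{j\in J}\ell_{b_j}$, $T=T_kP$ and $\tilde T=T_k\tilde P$. Since $BP=A\tilde P$, the polynomial
\[
E=BT-A\tilde T=A\,S_k\tilde P-B\,S_kP
\]
has degree less than $2d$ and coefficients of modulus at most $2^{d+1}\beta$. Hence $|E|\le e^{-\eps n+o(n)}$ on $|\zeta|\le2/s$.

We have $\max_{|\zeta|=1}|T|\ge1-n\beta\ge\frac12$. So $T=\alpha\prod_i\ell_{y_i}$, with fewer than $k$ factors and $|\alpha|\ge2^{-k}$. Let $\rho(\zeta)$ be the distance from $\zeta$ to $\{a_j:j\in J\}$, and put $\tau=s/16$. Considering separately $\br y\le2/s$ and $\br y>2/s$, we see that $\max(\tau,\rho(y))\ge s^2\br y/32$ for all $y$. Also $|\zeta-y|\ge|r-\rho(y)|$ when $\rho(\zeta)=r$. By \eqref{avg}, there is therefore $r\in[\tau,2\tau]$ with
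\[
|T|\ge2^{-k}\Big(\frac{s^2}{32e^4}\Big)^k=e^{-o(n)}\qquad\text{on }\{\rho=r\}.
\]
On $\{\rho\le r\}$ we have $|\zeta|\le2/s$, and \eqref{sep} gives $|B|\ge(s^2/8)^d=e^{-o(n)}$ there. Thus $|E|<|BT|$ on the boundary of $\{\rho<r\}$, which is a finite union of discs. By Rouch\'e's theorem, $A\tilde T=BT-E$ has as many zeros in this set as $BT$, hence fewer than $k$. But $A$ alone has $d\ge k$ zeros there, a contradiction.
\end{proof}

Condition on the coins outside $J_0$, and order $J_0$ uniformly at random. For $0\le i\le m'$, let $P^{[i]}$ be the outcome that uses $b_j$ at the first $i$ indices of $J_0$ and $a_j$ at the rest. With $p_i=2^{-m'}\binom{m'}i$, the conditional probability that $P_n$ is flat equals
\[
\mathbb E\sum_ip_i\,\mathbf 1\{P^{[i]}\text{ is flat}\}.
\]
Split the integers into blocks of $Lk$ consecutive values, and put $p_i=0$ outside $[0,m']$. By Lemma \ref{rouche}, each block contains at most $k$ values of $i$ for which $P^{[i]}$ is flat. The sequence $p_i$ is unimodal. So, apart from three central blocks, its maximum on a block is at most its average on the neighbouring block nearer the mode. Since $\max_ip_i\le1/\sqrt{m'}$, we get for large $n$
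\[
\PP(P_n\text{ is flat})\le k\Big(\frac1{Lk}+\frac3{\sqrt{m'}}\Big)\le\frac1L+\frac{96k}{\sqrt m}.
\]
Let $n\to\infty$ and then $L\to\infty$. This proves Proposition \ref{propB}, and completes the proofs of Theorems \ref{main} and \ref{sparse}. \qed

\begin{thebibliography}{99}
\bibitem{amp} J.~Angst, D.~Malicet and G.~Poly, Almost sure behavior of the critical points of random polynomials, arXiv:2301.06973.
\bibitem{anp} J.~Angst, O.~Nguyen and G.~Poly, Convergence of higher derivatives of random polynomials with independent roots, arXiv:2601.01212.
\bibitem{bhs} R.~B{\o}gvad, C.~H\"agg and B.~Shapiro, Rodrigues' descendants of a polynomial and Boutroux curves, arXiv:2107.05710.
\bibitem{blr} S.-S.~Byun, J.~Lee and T.~R.~Reddy, Zeros of random polynomials and their higher derivatives, \emph{Trans. Amer. Math. Soc.} 375 (2022); arXiv:1801.08974.
\bibitem{erdos} P.~Erd\H os, On a lemma of Littlewood and Offord, \emph{Bull. Amer. Math. Soc.} 51 (1945).
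\bibitem{et} P.~Erd\H os and P.~Tur\'an, On the distribution of roots of polynomials, \emph{Ann. of Math.} 51 (1950).
\bibitem{hs} C.~H\"agg and B.~Shapiro, The full shadow of a polynomial II. Vanishing root masses and holes, arXiv:2610.40842.
\bibitem{hor} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{hk} J.~Hoskins and Z.~Kabluchko, Dynamics of zeroes under repeated differentiation, \emph{Exp. Math.} 32 (2023); arXiv:2010.14320.
\bibitem{jalowy} J.~Jalowy, Heat flow and repeated differentiation of polynomials with i.i.d.\ roots, arXiv:2609.24867.
\bibitem{kab} Z.~Kabluchko, Critical points of random polynomials with independent identically distributed roots, \emph{Proc. Amer. Math. Soc.} 143 (2015).
\bibitem{lubell} D.~Lubell, A short proof of Sperner's lemma, \emph{J. Combin. Theory} 1 (1966).
\bibitem{mv} M.~Michelen and X.-T.~Vu, Zeros of a growing number of derivatives of random polynomials with independent roots, \emph{Proc. Amer. Math. Soc.} 152 (2024).
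\bibitem{orourke} S.~O'Rourke, Repeated differentiation of random polynomials with i.i.d.\ rotationally invariant roots, arXiv:2609.23909.
\bibitem{os} S.~O'Rourke and S.~Steinerberger, A nonlocal transport equation modeling complex roots of polynomials under differentiation, \emph{Proc. Amer. Math. Soc.} 149 (2021).
\bibitem{pr} R.~Pemantle and I.~Rivin, The distribution of zeros of the derivative of a random polynomial, in \emph{Advances in Combinatorics}, Springer, 2013.
\bibitem{reddy} T.~R.~Reddy, Limiting empirical distribution of zeros and critical points of random polynomials agree in general, arXiv:1609.00675.
\bibitem{zhu} H.~Zhu, Convergence for small-order derivatives of random polynomials with independent roots, arXiv:2609.15984.
\end{thebibliography}
\end{document}
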